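\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[hmargin=3.2cm,vmargin=3.2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\A}{\mathbf A}
\newcommand{\bL}{\mathbf L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Aut}{\operatorname{Aut}}

\title[The tautological ring of the moduli of K3 surfaces]{The tautological ring of the moduli of K3 surfaces is not finitely generated}
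\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The tautological ring of the moduli space of curves is finite-dimensional. We prove that the corresponding statement for K3 surfaces of genus $g$ fails for a set of $g$ of density one: the irreducible Noether--Lefschetz loci of codimension $10$ span an infinite-dimensional subspace of the Chow group. In particular, the tautological ring does not inject into cohomology.
\end{abstract}

\maketitle

\section{Introduction}

On the moduli space $\M_g$ of smooth curves, the kappa classes generate a subring $R^\bullet(\M_g)$ of the rational Chow ring. Much of its appeal lies in its small size. It is finite-dimensional by construction, and Looijenga \cite{Lo} showed that it ends in degree $g-2$, whereas the full Chow ring is expected to be enormous for large $g$.

A similar picture has been emerging for the moduli space $\F_g$ of quasi-polarized K3 surfaces of genus $g$. Van der Geer and Katsura \cite{vdGK} computed the subring generated by the Hodge class $\lambda$. Marian, Oprea and Pandharipande \cite{MOP} added Noether--Lefschetz loci and kappa classes, and Pandharipande and Yin \cite{PY} proved that the kappa classes are redundant. Building on \cite{BLMM}, Petersen \cite{Pe} showed that the image of this ring in cohomology vanishes above degree $34$. For $g=2$ the whole Chow ring is tautological and injects into cohomology \cite{COP}.

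Let us fix the definitions. Consider a primitive sublattice $\Lambda$ of the K3 lattice, of signature $(1,k)$ and containing the polarization. The periods orthogonal to $\Lambda$ form an orthogonal modular variety, whose image in $\F_g$ is an irreducible subvariety of codimension $k$. These subvarieties are the \emph{Noether--Lefschetz loci}, and their classes generate the \emph{tautological ring} $R^\bullet(\F_g)\subset\CH^\bullet_\Q(\F_g)$. Summing over all embeddings of a given abstract lattice produces the \emph{Heegner cycles}. These span a finite-dimensional space, by the modularity theorem of Zhang \cite{Zh} and Bruinier--Raum \cite{BR}. But from rank $11$ on a lattice may have several inequivalent embeddings, so this does not settle the finite generation of $R^\bullet(\F_g)$. Li and Ye \cite[Question 1.3]{LY} have recently asked whether the span of the Heegner cycles contains the classes of their irreducible components, pointing out that finite generation would follow.

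We show that the answer is no, and that the tautological ring is not small at all. \emph{For all $g$ in a set of density one, $R^{10}(\F_g)$ is infinite-dimensional}, and so is the kernel of its cycle class map. This cannot happen in lower codimension. The proof that the kernel is nonzero, and that the question of Li and Ye has a negative answer, uses no automorphic forms. To pass from one class to infinitely many we use the Galois representations attached to definite orthogonal groups \cite{Shin}. Like \cite{BLMM}, that result rests on the stabilized twisted trace formula, and hence on the weighted fundamental lemma.

Our classes are signed sums of Galois conjugate Noether--Lefschetz loci, analogous to the genus character sums of Gross, Kohnen and Zagier \cite{GKZ}. We detect them modulo a prime $p$ dividing $g-1$ exactly once. There $\F_g$ acquires ordinary double points, as Ogus \cite{Og} discovered, and the parity of the multiplicity of a cycle at these points carries information about its $2$-adic Abel--Jacobi class. Several ideas are borrowed. Nodal degenerations were used to detect cycles by Clemens \cite{Cl}, component groups to detect Heegner points by Bertolini and Darmon \cite{BD}, and fields of definition to separate cycles by Schoen \cite{Sch}. The comparison of signed and unsigned sums modulo $2$ goes back to Heegner and Birch \cite{Bi}, and Lemma \ref{norm} is modelled on Kolyvagin's norm relations \cite{Ko}.

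\section{The main result}

Put $m=g-1$. We change the sign of the intersection form, so that the primitive cohomology lattice is $L=U^2\oplus E_8^2\oplus\langle 2m\rangle$, of signature $(19,2)$. Thus $L_v\cong U^{10}\oplus\langle2m\rangle$ for every prime $v$. Write $V=L\otimes\Q$ and $Q(x)=\frac12(x,x)$, and let $D$ be the space of oriented negative planes in $V_{\mathbf R}$. The spinor norm $\nu$ is normalized so that the reflection $s_x$ has $\nu(s_x)=Q(x)$. If $W\subset V$ is positive definite, $H=O(W^\perp)$, and $J\subset H(\A_f)$ is compact open, we put
$$\Sh_J=H(\Q)\backslash D_W\times H(\A_f)/J,$$
where $D_W\subset D$ consists of the planes orthogonal to $W$. Shimura varieties are regarded as stacks over $\Q$. Cycles have integer coefficients, and Chow groups have rational coefficients, so they inject under extension of the ground field.

We first record what modularity gives.

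\begin{thm}[after Zhang and Bruinier--Raum]
For $k\le9$, the space $R^k(\F_g)$ is spanned by Heegner cycles and is finite-dimensional.
\end{thm}

\begin{proof}
The Heegner cycles of codimension $k$ are Fourier coefficients of a Siegel modular form \cite{Zh,BR}, so their span is finite-dimensional. The space $R^k(\F_g)$ is spanned by Noether--Lefschetz loci, by the excess intersection formula and because $\lambda$ is a combination of Noether--Lefschetz divisors on each of them \cite{BKPS}. Each such locus is a component of a primitive Heegner cycle, which lies in the span of the Heegner cycles and is the image of a single $\Sh_J$ \cite[Section 3]{LY}. For $k\leq 9$, each $L_v\cap W_v^\perp$ contains a unimodular sublattice of rank at least $20-2k\ge2$. So $J_v$ contains reflections of every unit spinor norm, and $\Sh_J$ is connected by strong approximation.
\end{proof}

\begin{thm}\label{main}
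Fix a prime $p\equiv1\pmod4$ and distinct primes $q_0,\dots,q_4\equiv1\pmod{4p}$. Suppose that $m$ is sufficiently large in terms of these primes, that $p\mid m$, and that
$$\Big(\frac{m/p}{p}\Big)=1,\qquad\Big(\frac m{q_0}\Big)=-1,\qquad\Big(\frac m{q_i}\Big)=1\quad(1\le i\le4).$$
Then the kernel of $R^{10}(\F_{m+1})\to H^{20}(\F_{m+1},\Q)$ is infinite-dimensional.
\end{thm}

The proof requires some preparation. We assume the hypotheses of the theorem throughout, and call a prime $r$ \emph{admissible} if $r\equiv1\pmod{4p}$ and $(\frac mr)=1$.

\subsection*{Splitting Heegner cycles}
Let $A$ be the prime-to-$p$ part of $L^\vee/L$. A \emph{marked lattice} in $V$ is a lattice $M$ in the genus of $L$, with an isometry from $A$ to the prime-to-$p$ part of $M^\vee/M$. We put $\bar M=M_p/pM_p^\vee$, a nondegenerate quadratic space of dimension $20$ over $\mathbf F_p$. The marked lattices form one orbit under $O(V)(\A_f)$, with stabilizer $K=O(L_p)\times K^p$. Let
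$$S=O(V)\backslash D\times\{\text{marked lattices}\}.$$
Marking the whole discriminant group gives $\F_g$, which is therefore a double cover of $S$. It suffices to construct our classes on $S$. Let $K_1=O(L_p)\times K_1^p$ be the subgroup of $K$ acting trivially on $L/q_0L$, and let $\pi\colon X\to S$ be the corresponding cover. Since $K_1$ is neat, $X$ is a smooth variety.

Consider $10$-tuples $x=(x_i)$ of linearly independent vectors in $M^\vee\cap M_p$ which span a positive definite subspace $W$. The \emph{type} $\tau$ of $x$ consists of its Gram matrix and its class in $A^{10}$. We only use types for which
\begin{equation}\label{rankone}
Q(t_1x_1+\dots+t_{10}x_{10})\equiv t_1^2\pmod p.
\end{equation}
Call $x$ \emph{$p$-primitive} if it is linearly independent in $\bar M$. Let $\cZ(\tau)\to S$ be the stack of triples $(z,M,x)$, where $x$ is $p$-primitive of type $\tau$ and $z\in D_W$.

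Let $n$ be squarefree and prime to $2m$. Two marked lattices $M,M'$ are \emph{$n$-neighbours} if $M/(M\cap M')\cong(\Z/n)^{10}$ and their markings agree. This defines a Hecke correspondence $T_n=\prod_{r\mid n}T_r$. Let $\cZ_n(\tau)$ be the stack of $(z,M,x,M')$, where $(z,M,x)\in\cZ(\tau)$ and $M'$ is an $n$-neighbour of $M$ such that $Q$ vanishes modulo $n$ on $M'\cap W$. We map it to $S$ by $(z,M')$. The images of its components pull back to sums of Noether--Lefschetz loci on $\F_g$.

For a prime $s\equiv1\pmod4$, let $\chi_s$ be the character of $\Q(\sqrt s)$. Choose $\sigma_s$ in an inertia group at $s$ with $\chi_s(\sigma_s)=-1$. A \emph{sign function for $s$} on a stack over $\Q$ is a locally constant function $\varepsilon_s$ on its $\bar\Q$-points, with values $\pm1$, such that $\varepsilon_s(\sigma y)=\chi_s(\sigma)\varepsilon_s(y)$. Equivalently, it is a regular function whose square is $s$.

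\begin{lem}\label{sign}
The stack $\cZ(\tau)$ has a sign function for $p$. The stack $\cZ_n(\tau)$ has a sign function for every admissible $r\mid n$.
\end{lem}

\begin{proof}
By Witt's theorem we may fix $x$. Both stacks are then finite disjoint unions of stacks $\Sh_J$, where $J$ is the stabilizer of $M$, respectively of $(M,M')$. As an idele class character, $\chi_s$ is even and ramified only at $s$. If $\chi_s\circ\nu$ is trivial on $J$, then $[z,h]\mapsto\chi_s(\nu(h))$ is well defined, and it is a sign function by Shimura reciprocity. So we compute $\nu(J_v)$ modulo squares.

For $v\ne p$, an isometry of $L_v$ which is trivial on the discriminant group extends to $U^{11}$, so its spinor norm is a unit.

Let $v=p$. By \eqref{rankone}, the span of $x$ in $\bar M$ has a radical of dimension $9$. Its orthogonal complement is spanned by this radical and a vector $t\in M_p\cap W_p^\perp$ with $Q(t)=-1$. By $p$-primitivity, $pM_p^\vee/pM_p$ is spanned by a vector $e\in W_p^\perp$, and $Q(e)$ is $m$ times a square. Any element of $J_p$ becomes unipotent modulo $p$ after multiplication by powers of $s_t$ and $s_e$, and then it has trivial spinor norm. Since $-1$ and $m/p$ are squares in $\Z_p$, we get $\nu(J_p)\subset\langle p\rangle$. The local components at $p$ of $\chi_p$, and of $\chi_r$ for $r\equiv1\pmod{4p}$, are trivial on this group.

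Let $v=r$ divide $n$. Then $J_r$ fixes pointwise a maximal isotropic subspace $I$ of $M'/rM'$. An element acting trivially on the line $I^\perp/I$ is unipotent modulo $r$ and has trivial spinor norm. An element acting by $-1$ has spinor norm $m$, which is a square if $r$ is admissible.
\end{proof}

Fix such sign functions, and pull $\varepsilon_p$ back to $\cZ_n(\tau)$. Let $Z^+(\tau)$ and $Z_n^+(\tau)$ be the cycles on $S$ obtained by pushing forward the loci $\varepsilon_p=1$.

\begin{lem}\label{norm}
We have $Z_n^+(\tau)\equiv T_nZ^+(\tau)\pmod2$ as cycles.
\end{lem}

\begin{proof}
Fix $z$, $x$ and $M'$, and suppose that $M'\cap W$ is not isotropic modulo some prime $r\mid n$. We must show that $M'$ has an even number of $n$-neighbours $M$ with $(z,M,x)\in\cZ(\tau)$ and $\varepsilon_p=1$. The lattice $M'\cap W^\perp$ has rank $11$, and its radical modulo $r$ has dimension at most $9$. So over $\Z_r$ it contains orthogonal vectors $t_1,t_2$ of unit norm. The group $\langle s_{t_1},s_{t_2}\rangle\subset H(\Q_r)$, of order $4$, permutes the lattices $M$ in question, since $\chi_p$ is unramified at $r$. A fixed lattice is self-dual at $r$ and splits into eigenspaces, so it contains $t_1$ and $t_2$. This is impossible, because the quadratic form has rank one on the image of $M\cap M'$ in $M'/rM'$. Hence all orbits have even size.
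\end{proof}

\begin{lem}\label{lift}
Let $b=q_0q_4$. There is an effective cycle $Y(\tau)$ on $X$, defined over $\Q(\sqrt p,\sqrt{q_0},\sqrt{q_4})$, such that $\pi_*(1+\sigma_{q_4})Y(\tau)$ is the pushforward of the locus $\varepsilon_p=1$ in $\cZ_b(\tau)$, with each component counted an odd number of times.
\end{lem}

\begin{proof}
For each piece $\Sh_J$ of $\cZ_b(\tau)$, let $J_1\subset J$ be the subgroup acting trivially on $M'/q_0M'$. Then $\Sh_{J_1}\to S$ lifts to $X$. By the proof of Lemma \ref{sign}, $\Sh_{J_1}$ has a sign function $\varepsilon_{q_0}$, and $J/J_1$ has order $q_0^k$ or $2q_0^k$ for some $k$. In the second case the elements of even order change the sign of $\varepsilon_{q_0}$, because $m$ is not a square modulo $q_0$; we then keep only the locus $\varepsilon_{q_0}=1$. Either way we obtain a cover of $\Sh_J$ of odd degree, defined over $\Q(\sqrt{q_0})$. Let $Y(\tau)$ be the pushforward to $X$ of the loci $\varepsilon_p=\varepsilon_{q_4}=1$ in these covers.
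\end{proof}

\subsection*{Reduction modulo $p$}
Let $V'$ be the positive definite quadratic space which is isomorphic to $V$ at all primes other than $p$. The integral lattices in $V'_p$ with discriminant group of order $p$ are all isometric. Each is the sum of a non-split unimodular lattice of rank $20$ and a line $\Z_pe$, where $Q(e)/p$ is a non-square unit. We define marked lattices in $V'$ as before, imposing this condition at $p$. Types and neighbours are defined as before too. Let $\Sigma$ be the finite set of isomorphism classes of marked lattices in $V'$.

Put $\Omega=\Q_p^{\mathrm{ur}}(\sqrt p)$, with ring of integers $\mathcal O$. For a cycle $C$ defined over $\Omega$, we write $\mult_\xi C$ for the multiplicity at a point $\xi$ of its closure over $\mathcal O$. On a stack this is computed in an \'etale chart.

\begin{prop}\label{model}
The map $\pi$ extends to a finite \'etale map $\cX\to\cS$ of regular flat models over $\Z_p$, and the $T_n$ extend to finite \'etale correspondences on $\cS$. Moreover:
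\begin{enumerate}[(i)]
\item $\cS$ is smooth except for ordinary double points in the special fibre. These \emph{nodes} correspond to marked lattices in $V'$, compatibly with automorphisms and with the $T_n$.
\item Every node of $\cX$ is $\mathbf F_p$-rational, and Frobenius interchanges the two rulings of its tangent cone.
\item If a node $M$ lies on the closure of the image of $\cZ(\tau)$, then $M^\vee$ contains a tuple of type $\tau$. Each $p$-primitive tuple of type $\tau$ contributes one smooth branch to the closure of $Z^+(\tau)$. In particular, if all tuples of type $\tau$ in $M^\vee$ are $p$-primitive, their number is $\mult_MZ^+(\tau)$.
\item $X$ has a smooth compactification $\bar X$ with proper models over $\Z_p$ and over $\Z_{q_i}$, $1\le i\le4$, in which the boundary is a relative normal crossings divisor inside the smooth locus. The models at the $q_i$ are smooth, and the model at $p$ has interior $\cX$.
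\end{enumerate}
\end{prop}

\begin{proof}
Let $\tilde V=V\oplus\Q x_0$ with $Q(x_0)=m$. As $-1$ is a square modulo $p$, the lattice $L_p\oplus\Z_px_0$ has index $p$ in a self-dual lattice. Let $\tilde\cS$ be the smooth integral model of the Shimura variety for $O(\tilde V)$ with this level at $p$ and infinite level away from $p$. We recall its properties from \cite[Sections 4--5]{MP16} and \cite[Sections 6--7]{HP}. (These papers work with $\mathrm{GSpin}$. One divides by the centre to get to $SO$, and passes to $O$ by transport of structure along a reflection.)

A point over $\bar{\mathbf F}_p$ has a crystal. This is a self-dual lattice $\bL$ over the Witt vectors $\breve\Z_p$, with a Frobenius-linear isometry $\Phi$ of $\bL[1/p]$ such that $(\bL+\Phi^{-1}\bL)/\bL$ has length one. The Hodge line is the image of $p\Phi^{-1}\bL$ in $\bL/p$. Deformations over nilpotent divided power thickenings correspond to isotropic lifts of this line. A special quasi-endomorphism gives a $\Phi$-fixed vector, and it is integral at $p$ if and only if this vector lies in $\bL$. Its deformation locus is then cut out by one equation, which on such thickenings says that the vector stays orthogonal to the line. Finally, the points where $\Phi$ has slope zero correspond to the $O(\tilde V')$-orbits of pairs $(\bL,\eta)$. Here $\tilde V'=V'\oplus\Q x_0$ is the space of special quasi-endomorphisms, $\bL\subset\tilde V'\otimes\breve\Q_p$ is any lattice as above, and $\eta\colon\tilde V\otimes\A_f^p\to\tilde V'\otimes\A_f^p$ is the level structure. Frobenius replaces $\bL$ by $\Phi\bL$.

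Let $\cS_\infty\subset\tilde\cS$ be the locus where $\eta(x_0)$ is a special endomorphism, integral at $p$. Its generic fibre is the Shimura variety for $O(V)$ whose level at $p$ is the discriminant kernel of $L_p$. This kernel and $-1$ generate $O(L_p)$, and $-1\in O(L_p)$ acts on the Shimura variety as $-1\in O(V)(\A_f^p)$ does. So we take $\cS=[\cS_\infty/{\pm K^p}]$ and $\cX=[\cS_\infty/{\pm K_1^p}]$.

(i) Since $p^2\nmid m$, the vector $x_0$ is nonzero in $\bL/p$. So $\cS_\infty$ is smooth unless $x_0$ spans the Hodge line. Suppose that it does, and choose an isotropic $f\in\bL$ with $(f,x_0)=1$. The isotropic lifts of the line are spanned by $x_0+y-(m+Q(y))f$, with $y\perp x_0,f$. Pairing with $x_0$ gives the equation $Q(y)=m$, up to terms of higher order. This is an ordinary double point on a regular scheme.

At such a point $\bL\cap\Phi^{-1}\bL=\bL_0\oplus\breve\Z_px_0$, where $\bL_0=\bL\cap x_0^\perp$. The only self-dual lattices containing this one are $\bL$ and $s_{x_0}\bL$. Hence $\Phi^{-1}\bL=s_{x_0}\bL$ and $\Phi\bL_0=\bL_0$. So $\Phi$ has slope zero, and $\bL_0=M_p\otimes\breve\Z_p$ for a lattice $M_p\subset V_p'$ with discriminant group of order $p$. Conversely, given $M_p$, the two self-dual overlattices of $(M_p\oplus\Z_px_0)\otimes\breve\Z_p$ are interchanged by $\Phi$, since $\tilde V'_p$ has no self-dual lattice. So both define nodes. They are also interchanged by $-s_{x_0}$, which is $-1$ on $V'$, so the two nodes differ by $-1\in O(V)(\A_f^p)$. This proves (i).

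(ii) We have just seen that Frobenius acts on the nodes of $\cS_\infty$ as $-1$ does, so it fixes the nodes of $\cX$. The tangent space at a node is $\bar M\otimes\bar{\mathbf F}_p$, and the deformation locus of $x\in V'\cap M_p$ has tangent space $\bar x^\perp$. This locus is determined by $\pm\eta^{-1}(x)$, so it is stable under Frobenius. Thus the projectivized tangent cone, with its $\mathbf F_p$-structure, is the quadric of $\bar M$, which is non-split.

(iii) The stack of tuples of special quasi-endomorphisms of type $\tau$, orthogonal to $x_0$ and integral at $p$, is finite and unramified over $\cS$. Its generic fibre contains $\cZ(\tau)$ as an open and closed substack. This gives the first claim. At a node with a $p$-primitive tuple $x$, the ten equations have independent linear parts $(x_i,y)$, so the complete local ring $R$ of this stack is regular. We have $p\neq0$ in $R$, because $Q$ does not vanish on $x^\perp\subset\bar M$.

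The generic fibre of $R$ lies in $\cZ(\tau)$. Otherwise, for some integers $c$ and $t_i$, with the $t_i$ not all divisible by $p$, the quasi-endomorphism $(\sum t_ix_i+cx_0)/p$ would be integral at the generic point. It would extend over the normal ring $R$, and hence lie in $\bL^\Phi=M_p\oplus\Z_px_0$, contradicting $p$-primitivity. Lemma \ref{sign} and normality now give $\sqrt p\in R$. So over $\mathcal O$ the branch breaks into two copies of $\operatorname{Spec}R$, distinguished by $\varepsilon_p$. They are smooth over $\mathcal O$, since $p$ vanishes to order exactly two in $R$. Exactly one of them belongs to $Z^+(\tau)$.

(iv) For a sufficiently fine smooth cone decomposition, the normal integral models of $\mathrm{GSpin}$ Shimura varieties have toroidal compactifications which are toric embeddings along each boundary stratum, and all of whose complete local rings already occur in the interior \cite[Theorems 1 and 4.1.5]{MP19}. Our singularities are isolated, and absent at the $q_i$. So these compactifications are smooth along the boundary, which has relative normal crossings.

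Each geometric component of $X$ is the quotient of a component of such a variety by a group $\Gamma/\Gamma'$ of order at most two, where $\Gamma$ is neat and $\Gamma'$ is the kernel of the spinor norm. We choose the cone decomposition to be invariant and pass to the quotient. It remains to see that $\Gamma/\Gamma'$ acts freely. It does so on the compactification in characteristic zero, because $\Gamma$ is neat and its unipotent elements lie in $\Gamma'$. It then acts freely on the smooth locus in odd characteristic, since fixed points would lift. At a node the stabilizer is a finite group of isometries which are trivial modulo $q_0$, so it is trivial.
\end{proof}

\subsection*{A parity constraint}
Let $\mathsf T$ be $H^{19}(\bar X_{\bar\Q},\Z_2(10))$ modulo torsion. Call a cycle of codimension $10$ on $\bar X$ \emph{null} if its class in the geometric cohomology group $H^{20}(\bar X,\Z_2(10))$ vanishes. A null cycle defined over a field $F$ has an Abel--Jacobi class in $H^1(F,\mathsf T)$.

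\begin{lem}\label{parity}
Let $C$ and $C'$ be null cycles, defined over $\Omega$ and over $\Q_p(\sqrt p)$ respectively. If the Abel--Jacobi class of $C$ in $H^1(\Omega,\mathsf T)$ vanishes, then
$$\sum_{\xi}\mult_\xi C\cdot\mult_\xi C'$$
is even, where $\xi$ runs over the nodes of $\cX$.
\end{lem}

\begin{proof}
Let $\bar\cX$ be the proper model at $p$, and let $\cY$ be the blow-up of $\bar\cX_{\mathcal O}$ at the nodes. It is regular. The exceptional divisor $E$ is a disjoint union of smooth quadrics $i_\xi\colon E_\xi\to\cY$ of dimension $19$, with hyperplane class $h$ and normal bundle $\mathcal O(-1)$. Let $z,z'\in H^{20}(\cY,\Z_2(10))$ be the classes of the closures of $C$ and $C'$, and let $n_\xi,n'_\xi$ be their multiplicities. Then $n_\xi=\deg(i_\xi^*z\cdot h^9)$, and likewise for $n'_\xi$.

Since $\deg h^{19}=2$, the class
$$w=z'+\tfrac12\sum_\xi n'_\xi\,i_{\xi*}h^9\ \in\ H^{20}(\cY,\Q_2(10))$$
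restricts to zero on $E$. As $E$ has no odd cohomology, $w$ is the pullback of a unique class in $H^{20}(\bar\cX_{\mathcal O},\Q_2(10))=H^{20}(\bar\cX_{\bar{\mathbf F}_p},\Q_2(10))$. This class is fixed by Frobenius, because $C'$ is defined over $\Q_p(\sqrt p)$. It also dies on the geometric generic fibre, so it lies in the image of the vanishing cycle groups $R^{19}\Phi(\Q_2(10))_\xi$. Each of these is spanned by the difference of the two rulings of the tangent cone \cite[XV, 2.2]{SGA}, so Frobenius acts on it by $-1$, by Proposition \ref{model}(ii). Hence $w=0$.

Thus the integral class $z'$ and the class $-\frac12\sum n_\xi'h^9\in H^{20}_E(\cY,\Q_2(10))$ have the same image in $H^{20}(\cY,\Q_2(10))$. A homotopy between them, restricted to $\cY\setminus E$ and reduced modulo $\Z_2$, is a class
$$\beta\in H^{19}(\cY\setminus E,\Q_2/\Z_2(10)).$$
Its Bockstein is $\pm z'$, and its residue along $E_\xi$ is $\frac12n'_\xi h^9$. So the residue of $\beta\cup z$ along $E$ has total degree $\frac12\sum n_\xi n'_\xi$ in $\Q_2/\Z_2$.

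Pushforward along the proper map $\cY\to\operatorname{Spec}\mathcal O$ commutes with residues. So this degree is also the trace of $(\beta\cup z)|_{\bar X_\Omega}$ in $H^1(\Omega,\Q_2/\Z_2(1))=\Q_2/\Z_2$. By the Hochschild--Serre spectral sequence, the trace is obtained by pairing the Abel--Jacobi class of $C$ with the restriction $\bar\beta$ of $\beta$ to the geometric generic fibre. Since $C'$ is null, $\bar\beta$ lifts to $\Q_2$-coefficients. Pairing with it therefore kills torsion and factors through $\mathsf T$. So the trace is zero.
\end{proof}

\subsection*{Choosing the cycles}
We now look for two Heegner cycles which have exactly one node in common.

\begin{lem}\label{lattice}
For $m$ sufficiently large there are a marked lattice $M_0\subset V'$ and $10$-tuples $y,y'$ in $M_0^\vee\cap M_{0,p}$ with the following properties.
\begin{enumerate}[(i)]
\item Both tuples are $p$-primitive and satisfy \eqref{rankone}.
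\item For each $i$, both tuples are linearly independent in $M_0^\vee/q_iM_0^\vee$, and $Q$ vanishes modulo $q_i^2$ on the span of each.
\item If $M\subset V'$ is a marked lattice and $u,u'$ are tuples in $M^\vee$ of the same types as $y,y'$, then there is a unique isomorphism $(M,u,u')\cong(M_0,y,y')$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix an odd prime $\ell$ which is a non-square modulo $p$ and $q_0$, and a nonzero square modulo $q_1,\dots,q_4$. Choose $e\in V'$ with $Q(e)=p\ell$. There is a marked lattice $M_0\ni e$ with $(e,M_0)=p\Z$. Indeed, this is a local question; away from $p$ it is solved by a summand $U$, and at $p$ by the choice of $\ell$. Put
$$N=M_0\cap e^\perp,\qquad P=M_0^\vee\cap e^\perp.$$
Then $P\to A$ is onto with kernel $N$. The dual $P^\vee$ is the projection of $M_0$ to $e^\perp$, and it contains $N$ with index $2\ell$. We have $\det N=4m\ell/p$, and every $N_v$ has a summand $U^8$.

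Moving $M_0$ by $O(e^\perp)(\A_f)$, we may replace $N$ by any lattice in its genus. By Siegel's formula \cite{Si}, the average number of vectors with $Q=k$ in this genus is at most $ck^9(\det N)^{-1/2}$. The constant $c$ is absolute, since the summand $U^8$ bounds the local density at $v$ by $(1-v^{-7})^{-1}$. So we can make the minimum of $N$, and hence that of $P^\vee$, tend to infinity with $m$. By the transference theorem, $P$ then has a basis whose lengths tend to zero.

Let $n_0=p\prod q_i^2$. The space $P/pP$ is the sum of nine hyperbolic planes and an anisotropic plane, and the latter has a basis of two vectors with $Q=1$. Also $P_{q_i}\cong U^{10}$, since $p\ell m$ is a square modulo $q_i$. So $P/n_0P$ has a basis $(y,y')$ satisfying (i) and (ii). Rescaling $y_2$ by a unit, we may assume that it differs from our short basis by an element of $SL_{20}(\Z/n_0)$. This element has a lift to $SL_{20}(\Z)$ whose size is bounded in terms of $n_0$. For large $m$ we thus get a basis $(y,y')$ of $P$ which satisfies (i) and (ii), and whose vectors all have square less than $\frac12$.

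Let $(M,u,u')$ be as in (iii). The types determine $(u_i,u'_j)$ modulo $\Z$, and $|(u_i,u_j')|<\frac12$ by Cauchy--Schwarz. So $(u_i,u'_j)=(y_i,y'_j)$. Hence there are exactly two isometries of $V'$ taking $(u,u')$ to $(y,y')$, and they differ by $s_e$. We may assume $(u,u')=(y,y')$. The marking of $M$ is then determined, since $P\to A$ is onto. We must show that $M$ is $M_0$ or $s_eM_0$, and that these are distinct.

We know that $M\supset N$, and that $M$ projects into $P^\vee$. For $v\nmid2\ell$ the determinant then forces $M_v=N_v\oplus\Z_ve$. Let $v\in\{2,\ell\}$, and choose $f\in M_{0,v}$ with $(f,e)=1$. Then $P_v^\vee/N_v$ has order $v$ and is generated by $f_0=f-e/(e,e)$, whose square is not integral. Hence $M_v\cap e^\perp=N_v$. If $M_v$ projected onto $N_v$, the determinant would force $e/v\in M_v$, which is impossible. So $M_v$ projects onto $P_v^\vee$, and the determinant shows that it is spanned by $N_v$, $e$ and $f_0+te/(e,e)$ for some $t\in\Z_v$. Integrality gives $t\equiv\pm1\pmod v$. The two signs give $M_{0,v}$ and $s_eM_{0,v}$, which agree for $v=2$ and differ for $v=\ell$.
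\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $M_0,y,y'$ as in Lemma \ref{lattice}, and put $a=q_1q_2q_3$ and $b=q_0q_4$. By part (ii) of that lemma, $M_0$ has a unique $a$-neighbour whose dual contains $y/a$. At a prime $q\mid a$ it is spanned by $y/q$ and the vectors of $M_0$ which are orthogonal to $y$ modulo $q$. The same holds for $y'/b$. Let $\tau$ and $\tau'$ be the types of $y/a$ and $y'/b$, and write $Z^+=Z^+(\tau)$ and $Y=Y(\tau')$.

We first claim that
\begin{equation}\label{odd}
\sum_\xi\mult_{\pi(\xi)}(T_aZ^+)\cdot\mult_\xi\big((1+\sigma_{q_4})Y\big)\quad\text{is odd,}
\end{equation}
where $\xi$ runs over the nodes of $\cX$. This sum equals
$$\sum_{M\in\Sigma}\frac1{|\Aut M|}\,\mult_M(T_aZ^+)\cdot\mult_M\big(\pi_*(1+\sigma_{q_4})Y\big).$$
If $M$ contributes, then $M^\vee$ contains tuples of the types of $y$ and $y'$, by Proposition \ref{model}(iii). So $M\cong M_0$. Let $n$ and $n'$ be the numbers of such tuples in $M_0^\vee$. By Lemma \ref{lattice}(iii), $\Aut M_0$ acts simply transitively on pairs of them. So they are all $p$-primitive, and $nn'=|\Aut M_0|$. By Proposition \ref{model}(iii) and the uniqueness of the neighbour, the first multiplicity is $n$. In the same way $T_bZ^+(\tau')$ has $n'$ smooth branches at $M_0$. They are permuted transitively by $\Aut M_0$, and they come from $\cZ_b(\tau')$, because $y'$ is isotropic modulo $b$. By Lemma \ref{lift} the second multiplicity is $kn'$ with $k$ odd. So the sum is $k$, which proves \eqref{odd}.

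Next, let $r\ne q_1,q_2$ be an admissible prime such that
\begin{equation}\label{cong}
T_r\equiv T_{q_3}\pmod2\quad\text{on the functions }\Sigma\to\Z.
\end{equation}
One such prime is $q_3$. Let $Y_r$ be the pushforward to $S$ of the locus in $\cZ_{q_1q_2r}(\tau)$ where $\varepsilon_p=\varepsilon_{q_1}=\varepsilon_{q_2}=\varepsilon_r=1$. It is defined over $F=\Q(\sqrt p,\sqrt{q_1},\sqrt{q_2},\sqrt r)\subset\Omega$. Put
$$c_r=(1-\sigma_{q_1})(1-\sigma_r)Y_r.$$
Let $\bar c_r$ be the closure of $\pi^*c_r$ in $\bar X$, let $C=(1-\sigma_{q_2})\bar c_r$, and let $C'$ be the closure of $(1-\sigma_{q_4})Y$. By Proposition \ref{model}(iv), inertia at $q_1,q_2,q_4$ acts trivially on the $2$-adic cohomology of $\bar X$ and of $X$. So $\bar c_r$, $C$ and $C'$ are null. In particular $c_r$ is homologically trivial. The cycle $C'$ is defined over $\Q_p(\sqrt p)$, since $q_0\equiv q_4\equiv1\pmod p$.

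Signs disappear modulo $2$, so Lemma \ref{norm} gives
$$(1-\sigma_{q_2})c_r\equiv Z^+_{q_1q_2r}(\tau)\equiv T_{q_1}T_{q_2}T_rZ^+\pmod 2.$$
Multiplicities commute with \'etale correspondences, so $\mult_\xi C\equiv\mult_{\pi(\xi)}(T_aZ^+)$ modulo $2$, by \eqref{cong}. It now follows from \eqref{odd} and Lemma \ref{parity} that
\begin{equation}\label{ram}
\text{the Abel--Jacobi class of $C$ is nonzero in }H^1(\Omega,\mathsf T).
\end{equation}

We deduce that $c_r\ne0$ in $\CH^{10}(S)$. Let $\mathsf H=H^{19}(X_{\bar\Q},\Q_2(10))$, and let $\mathsf B$ and $\mathsf T'$ be the kernel and the image of $\mathsf T\to\mathsf H$. Suppose that $c_r=0$. Then the Abel--Jacobi class of $\bar c_r$ in $H^1(F,\mathsf T')$ dies in $H^1(F,\mathsf H)$, so it is represented by a cocycle $\gamma\mapsto\gamma u-u$ with $u\in\mathsf H$. This cocycle is fixed by $\sigma_{q_2}$, which acts trivially on $\mathsf H$. Hence the class of $C$ vanishes in $H^1(F,\mathsf T')$ and comes from $H^1(F,\mathsf B)$. Now $\mathsf B\otimes\Q$ is the image under the Gysin map of $H^{17}(\tilde\partial,\Q_2(9))$, where $\tilde\partial$ is the normalization of the boundary. By Proposition \ref{model}(iv), $\mathsf B$ is therefore unramified at $p$ and pure of weight $-1$. So the torsion-free group $H^1(\Omega,\mathsf B)=\mathsf B(-1)$ has no nonzero vector fixed by a power of Frobenius, and every class in $H^1(F,\mathsf B)$ restricts to zero in it. This contradicts \eqref{ram}.

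The element $\sigma_r$ acts by $-1$ on $c_r$ and fixes $c_{r'}$ for $r'\ne r$. So the classes $c_r$ are linearly independent, and it remains to find infinitely many $r$.

The $T_r$ are simultaneously diagonalizable on the functions on $\Sigma$. Each system of eigenvalues comes from an automorphic representation of $SO(V')$ which is trivial at infinity and unramified outside $2m$, with Satake parameters $\alpha_r\in Sp_{20}$. Fix an isomorphism $\mathbf C\cong\bar\Q_2$. By \cite{Shin} there is a continuous representation of $\operatorname{Gal}(\bar\Q/\Q)$ on $\bar\Q_2^{20}$, unramified outside $2m$, in which $\mathrm{Frob}_r$ has the same characteristic polynomial as $r^{19/2}\alpha_r$. By Macdonald's formula for the Satake transform, the eigenvalue of $T_r$ is a fixed polynomial in $r^{\pm1}$ and the coefficients of this characteristic polynomial. It is thus a $2$-adically continuous function of $\mathrm{Frob}_r$. By Chebotarev's theorem there are infinitely many primes $r\equiv q_3\pmod{4m}$ for which all eigenvalues of $T_r-T_{q_3}$ are divisible by any prescribed power of $2$. These primes are admissible, and they satisfy \eqref{cong} if the power is large enough.
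\end{proof}

\begin{cor}
For all $g$ in a set of natural density one, the ring $R^\bullet(\F_g)$ is not finitely generated, does not inject into cohomology, and is not spanned by Heegner cycles.
\end{cor}

\begin{proof}
All three statements follow from the conclusion of Theorem \ref{main}, so we only need to count. The condition at $p$ holds for a proportion $(p-1)/2p^2$ of all $m$. These conditions are independent, and the sum of the proportions over $p\equiv1\pmod4$ diverges. For fixed $p$, take a long finite list of primes congruent to $1$ modulo $4p$. All but an arbitrarily small proportion of the $m$ are a non-square modulo one of them and a nonzero square modulo four others. So for any $\epsilon>0$, finitely many choices of $(p,q_0,\dots,q_4)$ cover a set of density at least $1-\epsilon$, and each choice has only finitely many exceptions.
\end{proof}

\begin{rem}
The result of \cite{Shin} enters only in the last paragraph of the proof of Theorem \ref{main}. The single class $c_{q_3}$ already gives the last two assertions of the corollary. It is nonzero and homologically trivial, and it is not Galois invariant, whereas Heegner cycles are defined over $\Q$.
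\end{rem}

\begin{rem}
Some authors include the complex conjugate component in a Noether--Lefschetz locus. This does not affect the result, since the $c_r$ are defined over totally real fields. It is essential, however, that different embeddings of a lattice give different loci. Our argument does not decide whether the finite-dimensional span of the Heegner cycles injects into cohomology. Nor does it cover every large genus; for instance, it says nothing when $g-1$ is prime.
\end{rem}

\begin{thebibliography}{BLMM17}
\small

\bibitem[BLMM17]{BLMM} N.~Bergeron, Z.~Li, J.~Millson and C.~Moeglin, \emph{The Noether--Lefschetz conjecture and generalizations}, Invent. Math. 208 (2017).

\bibitem[BD05]{BD} M.~Bertolini and H.~Darmon, \emph{Iwasawa's main conjecture for elliptic curves over anticyclotomic $\Z_p$-extensions}, Ann. of Math. 162 (2005).

\bibitem[Bir70]{Bi} B.~Birch, \emph{Elliptic curves and modular functions}, Symposia Mathematica IV, Academic Press, 1970.

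\bibitem[BKPS98]{BKPS} R.~Borcherds, L.~Katzarkov, T.~Pantev and N.~Shepherd-Barron, \emph{Families of K3 surfaces}, J. Algebraic Geom. 7 (1998).

\bibitem[BR15]{BR} J.~H. Bruinier and M.~Westerholt-Raum, \emph{Kudla's modularity conjecture and formal Fourier--Jacobi series}, Forum Math. Pi 3 (2015).

\bibitem[COP23]{COP} S.~Canning, D.~Oprea and R.~Pandharipande, \emph{The Chow ring of the moduli space of degree $2$ quasi-polarized K3 surfaces}, preprint, 2023.

\bibitem[Cle83]{Cl} H.~Clemens, \emph{Homological equivalence, modulo algebraic equivalence, is not finitely generated}, Publ. Math. IH\'ES 58 (1983).

\bibitem[DK73]{SGA} P.~Deligne and N.~Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique} (SGA 7 II), Lecture Notes in Math. 340, Springer, 1973.

\bibitem[vdGK05]{vdGK} G.~van der Geer and T.~Katsura, \emph{Note on tautological classes of moduli of K3 surfaces}, Mosc. Math. J. 5 (2005).

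\bibitem[GKZ87]{GKZ} B.~Gross, W.~Kohnen and D.~Zagier, \emph{Heegner points and derivatives of $L$-series. II}, Math. Ann. 278 (1987).

\bibitem[HP17]{HP} B.~Howard and G.~Pappas, \emph{Rapoport--Zink spaces for spinor groups}, Compos. Math. 153 (2017).

\bibitem[Kol90]{Ko} V.~Kolyvagin, \emph{Euler systems}, The Grothendieck Festschrift II, Birkh\"auser, 1990.

\bibitem[LY26]{LY} Z.~Li and Z.~Ye, \emph{Special cycles and Picard groups of Baily--Borel compactifications}, arXiv:2610.38187.

\bibitem[Loo95]{Lo} E.~Looijenga, \emph{On the tautological ring of $\M_g$}, Invent. Math. 121 (1995).

\bibitem[MP16]{MP16} K.~Madapusi Pera, \emph{Integral canonical models for spin Shimura varieties}, Compos. Math. 152 (2016).

\bibitem[MP19]{MP19} K.~Madapusi Pera, \emph{Toroidal compactifications of integral models of Shimura varieties of Hodge type}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).

\bibitem[MOP17]{MOP} A.~Marian, D.~Oprea and R.~Pandharipande, \emph{Segre classes and Hilbert schemes of points}, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017).

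\bibitem[Ogu79]{Og} A.~Ogus, \emph{Supersingular K3 crystals}, Ast\'erisque 64 (1979).

\bibitem[PY20]{PY} R.~Pandharipande and Q.~Yin, \emph{Relations in the tautological ring of the moduli space of K3 surfaces}, J. Eur. Math. Soc. 22 (2020).

\bibitem[Pet19]{Pe} D.~Petersen, \emph{A vanishing result for tautological classes on the moduli of K3 surfaces}, Amer. J. Math. 141 (2019).

\bibitem[Sch86]{Sch} C.~Schoen, \emph{Complex multiplication cycles on elliptic modular threefolds}, Duke Math. J. 53 (1986).

\bibitem[Shi24]{Shin} S.~W. Shin, \emph{Weak transfer from classical groups to general linear groups}, Essent. Number Theory 3 (2024).

\bibitem[Sie35]{Si} C.~L. Siegel, \emph{\"Uber die analytische Theorie der quadratischen Formen}, Ann. of Math. 36 (1935).

\bibitem[Zha09]{Zh} W.~Zhang, \emph{Modularity of generating functions of special cycles on Shimura varieties}, Ph.D. thesis, Columbia University, 2009.

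\end{thebibliography}

\end{document}
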